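\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),wide}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\fd}{\mathfrak d}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Relations between billiard reflections\\ and two-term spectral asymptotics on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find all relations between reflections in curved mirrors in $\R^d$ and $\Sph^d$, $d\ge3$. If a composition of any number of such reflections agrees with an isometry to infinite order at one ray, then it can be undone by cancelling repeated reflections and exchanging reflections in confocal quadrics. In particular, apart from quadrics, the action of a mirror system on an arbitrarily thin beam determines the mirrors. On the sphere, periodic billiard trajectories can have positive measure. We show that for boundaries of finite type this requires a great circle in the domain, an antipodal coincidence, or a quadric met from both sides. Consequently Weyl's two-term formula, and the Hassell--Ivrii asymptotics for the semiclassical Dirichlet-to-Neumann operator, hold for all smooth convex spherical domains of positive curvature and for all real-analytic domains in an open hemisphere.
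\end{abstract}

\section{Introduction}

Let $\Omega$ be a compact Riemannian manifold of dimension $d$ with smooth boundary. Let $N_-(\lambda)$ and $N_+(\lambda)$ count its Dirichlet and Neumann eigenvalues below $\lambda^2$. Let $N(\lambda;a_1,a_2)$ count the eigenvalues in $[a_1,a_2)$ of $\lambda^{-1}R(\lambda)$, where $R(\lambda)$ is the Dirichlet-to-Neumann operator at frequency $\lambda$. If the periodic billiard trajectories have measure zero, then by Ivrii \cite{Iv} and Hassell and Ivrii \cite{HI},
\begin{gather}
N_\pm(\lambda)=\frac{\omega_d\vol(\Omega)}{(2\pi)^d}\lambda^d\pm\frac{\omega_{d-1}\vol'(\partial\Omega)}{4(2\pi)^{d-1}}\lambda^{d-1}+o(\lambda^{d-1}),\label{weyl}\\
N(\lambda;a_1,a_2)=\bigl(\kappa(a_2)-\kappa(a_1)\bigr)\vol'(\partial\Omega)\lambda^{d-1}+o(\lambda^{d-1}).\label{dtn}
\end{gather}
Here $\omega_d$ is the volume of the unit ball and $\kappa$ is the explicit function of \cite[Theorem 1.2]{HI}.

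Both formulas fail for a hemisphere \cite[Remark 1.3(i)]{HI}. On the sphere, therefore, the dynamical hypothesis cannot simply be removed, and one needs to know how it can fail. A periodic family of positive measure gives a relation between reflections. The purpose of this paper is to determine these relations.

We work in $\R^d$ or $\Sph^d$ and call complete geodesics \emph{lines}. A \emph{chain} consists of lines $\ell_0,\dots,\ell_k$, \emph{vertices} $x_1,\dots,x_k$ and germs of smooth hypersurfaces $S_j\ni x_j$, the \emph{mirrors}. We require that $\ell_{j-1}$ meet $S_j$ transversally at $x_j$ and that $\ell_j=\iota_j\ell_{j-1}$, where $\iota_j$ is the reflection in the tangent hyperplane at $x_j$. There is no condition on the order of the vertices along the lines, and on $\Sph^d$ we do not distinguish a mirror from its antipode. Varying $\ell_0$ gives a germ of a diffeomorphism of the space of lines,
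\[
W:\ell_0\longmapsto\ell_k .
\]

A point of a hypersurface has \emph{finite type} if no line has contact of infinite order there. It is \emph{curved} if, in addition, the second fundamental form is nondegenerate. Every point of positive curvature is curved, and so is almost every point of finite type. A mirror is curved if it is so at its vertex. Only Taylor series will matter, so we identify mirrors that agree to infinite order.

Two moves preserve $W$. Both act on the Taylor series of the whole family of nearby chains.
\begin{itemize}
\item \emph{Cancellation}: delete two consecutive vertices that coincide, together with their mirrors.
\item \emph{Exchange}: replace two consecutive reflections in distinct confocal quadrics by reflections in the same quadrics in the opposite order (Lemma~\ref{exchange}).
\end{itemize}
Our main result is that there are no other relations.

\begin{theorem}\label{main}
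Let $d\ge3$. For a chain of curved mirrors in $\R^d$ or $\Sph^d$, of any length, the following are equivalent.
\begin{enumerate}
\item $W$ agrees with the identity to infinite order at $\ell_0$.
\item $W$ agrees to infinite order with an isometry, or with any rational map.
\item The chain can be reduced to the empty chain by cancellations and exchanges.
\end{enumerate}
In this case $\iota_k\cdots\iota_1=1$.
\end{theorem}

In Section~\ref{billiards} we deduce the spectral consequence.

\begin{theorem}\label{sphere}
Let $d\ge3$, and let $\Omega\subset\Sph^d$ be a connected smooth domain that contains no great circle. Assume that almost every boundary point has finite type.
\begin{enumerate}
\item If the periodic billiard trajectories have positive measure, then one of the following holds.
\begin{itemize}
\item[\textup{(A)}] At some curved point, $\partial\Omega$ and $-\partial\Omega$ have contact of infinite order, with $\Omega$ and $-\Omega$ on opposite sides.
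\item[\textup{(Q)}] Some quadric $\{Q=0\}$ of signature $(1,d)$ has contact of infinite order with $\partial\Omega$ at two points, with $\Omega$ on the side $Q>0$ at one and on the side $Q<0$ at the other.
\end{itemize}
\item The periodic trajectories have measure zero, and \eqref{weyl} and \eqref{dtn} hold, if $\Omega$ is convex. The same is true if $\partial\Omega$ is real-analytic, unless the antipodal map preserves a component of $\partial\Omega$ and exchanges its sides.
\end{enumerate}
In particular, \eqref{weyl} and \eqref{dtn} hold for every smooth convex domain in $\Sph^d$ with positively curved boundary, and for every real-analytic domain with closure in an open hemisphere.
\end{theorem}

\begin{remark}\label{rem}
\begin{enumerate}
\item Suppose that two chains of curved mirrors contain no quadrics and admit no cancellation. If their maps $W$ have the same Taylor series, then they have the same length, vertices and mirrors. To see this, apply Theorem~\ref{main} to one chain followed by the reverse of the other.

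\item The antipodal exception occurs. Take $\Omega=\{P>0\}$, with $P$ a generic form of degree $2m+1>2d-3$ close to $x_0|x|^{2m}$. Its zero set contains no line. Every trajectory that leaves a boundary point $x$ almost normally is reflected at $-x$ and closes up at $x$.

\item In $\R^d$, a physical trajectory with curved mirrors never satisfies the conditions of Theorem~\ref{main}; see Remark~\ref{euclid}. For positively curved boundaries and $d\ge3$, this gives the absence of absolutely periodic orbits conjectured in \cite{SV}. For boundaries of finite type it gives Plakhov's invisibility conjecture \cite[Conjecture 8.2]{Pl}. Orbits that are absolutely periodic to any finite order exist in the plane \cite{Ca}.

\item We do not treat $d=2$, or mirrors that are not curved. For the latter the list of relations is longer. For instance, a cone commutes with a sphere centred at its vertex.
\end{enumerate}
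\end{remark}

\begin{remark}
The earlier results known to us restrict either the number of reflections or the mirrors. Triangular orbits were treated by Rychlik \cite{Ry} and Vorobets \cite{Vo}, and on $\Sph^2$ in \cite{BKNZ}. Planar quadrilateral orbits were treated in \cite{GK}. Glutsyuk classified the planar relations of length four and discussed longer ones \cite{Gl1}. He also proved that commuting convex billiards in space forms are confocal quadrics \cite{Gl2}, which for smooth curved mirrors is the commutator case of Theorem~\ref{main}. For convex analytic domains see \cite{SV}, and for periodic families with flat mirrors see \cite{Fi,LG}.

Several ingredients below are borrowed. Complexifying the reflection law is Glutsyuk's approach. Lemma~\ref{berger} is a complex form of Berger's theorem on caustics \cite{Be,Gl2}. Lemma~\ref{exchange} is the double reflection theorem \cite{CCS,DR}. The two involutions at a glancing line are those of Melrose \cite{Me}. Ramification was used to exclude relations between algebraic maps of one variable by Cohen \cite{Co}.
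\end{remark}

\section{Reduction to independence of the vertices}

In this section we derive Theorem~\ref{main} from Proposition~\ref{free}, which says that each new vertex of a reduced chain is as independent of the earlier ones as it can be.

Put $n=d-1\ge2$. We regard all points as points of the complex projective space $\PP^d$, and hyperplanes as covectors. The metric defines a quadratic form $q$ on covectors, of rank $d$ for $\R^d$ and $d+1$ for $\Sph^d$. A hyperplane $\eta$ is \emph{null} if $q(\eta)=0$. Otherwise the reflection $\iota_\eta$ acts on covectors as the $q$-orthogonal reflection along $\eta$. Smooth quadrics are \emph{confocal} if their dual forms lie in one pencil $Q_t=Q-tq$. Let $\cL$ be the Grassmannian of lines, of dimension $2n$. In a generic affine chart we write a line as $\{(t,a+tb)\}$ with $a,b\in\C^n$.

\subsection*{Rays and vertices}

Let $\K$ be the fraction field of the ring of formal power series on $\cL$ at $\ell_0$. Taking Taylor series turns the lines and vertices of the chain into lines and points over $\K$. Call a line $\ell$ a \emph{ray} if the $2n$ differentials $da,db$ are independent, and put $E_\ell=\C(a,b)$. Each $\ell_j$ is a ray. A \emph{differential field} will mean an extension of some $E_\ell$ with commuting derivations extending $\partial_a,\partial_b$. We may change coordinates from one ray in it to another. We use three standard facts \cite{Ko}: the Wronskian criterion; minimal primes of tensor products of differential fields are differential ideals; and a subfield stable under a set of derivations is linearly disjoint, over its own constants, from the constants of the ambient field.

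Write a formal mirror $S$ as a graph over coordinates $u_1,\dots,u_n$. Let $K(S)$ be the field generated by the $u_i$, the graph function and all its derivatives. We call $S$ \emph{algebraic} if it lies in an algebraic hypersurface, with which we then identify it, and \emph{transcendental} otherwise. A \emph{vertex of type $S$} on a ray $\ell$ is an embedding of $K(S)$ in a differential field that respects the chain rule $df=\sum\partial_if\,du_i$, and whose point $x=(t,a+tb)$ lies on $\ell$. Let $K_x$ be the image and put $Y_x=K_xE_\ell$. The differentials $du,db$ form a basis, so the derivations
\begin{equation}\label{burgers}
D_l=\partial_{b_l}-t\,\partial_{a_l}\quad(1\le l\le n)\qquad\text{annihilate }K_x;\text{ in particular }D_lt=0 .
\end{equation}
Hence $Y_x=K_x(b)$ is purely transcendental over $K_x$. It is a differential field and contains the reflected ray.

\begin{lemma}\label{fields}
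\begin{enumerate}
\item If $x\neq y$ are vertices on one ray, then $K_x$ and $K_y$ are linearly disjoint over $\C$.
\item If $S$ is algebraic, the Galois group of $\ell\cap S$ over $E_\ell$ is the full symmetric group.
\item If $S$ is transcendental, then $Y_x/E_\ell$ is regular. If $F\subset\K$ is a differential field containing $E_\ell$, and the vertex $x$ is defined over $\K$ but not algebraic over $F$, then $Y_x$ and $F$ are linearly disjoint over $E_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The derivations \eqref{burgers} for $x$ and for $y$ together span all derivations. So suitable combinations of those for $x$ act on $K_y$ as the $\partial/\partial u_i$. They annihilate $K_x$, and their constants in $K_y$ are $\C$.

(ii) The group is doubly transitive by (i), and a simple tangent line gives a transposition.

(iii) A minimal prime of $Y_x\otimes_{E_\ell}Y_x$ gives two vertices on one ray. They are distinct because $t$ is transcendental over $E_\ell$. By (i) there is only one such prime, which proves regularity.

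The field $F(t)$ is stable under the $D_l$. It suffices to show that its field $C$ of $D$-constants is $\C(x)$, for then $F(x)$ and $K_x$ are linearly disjoint over $\C(x)$. Let $\delta_l$ extend $\partial_{a_l}$ from $F$ to $F(t)$ with $\delta_lt=0$, and put $\delta_0=\partial_t-\sum b_l\delta_l$. These derivations commute with each other and with the $D_l$. On $C$ they are the partial derivatives in $x$, with constants $\C$.

Let $\phi=A/B\in C$, with $A,B\in F[t]$ of degree at most $m$. Let $f_\alpha$ run through the elements $x^\gamma$ and $x^\gamma\phi$, $|\gamma|\le N$. For large $N$ we have $2\binom{N+d}d>\binom{N+m+d}d$. So there are $c_\alpha\in C$, not all zero, with
\begin{equation}\label{wr}
\textstyle\sum c_\alpha\delta^\gamma f_\alpha=0
\end{equation}
for $|\gamma|\le N+m$. All $f_\alpha$ solve $\partial_t^{N+m+1}(Bf)=0$, hence $\sum c_\alpha\partial_t^if_\alpha=0$ for every $i$. Since $\partial_t=\delta_0+\sum b_l\delta_l$ and the $b_l$ are algebraically independent over $C$, \eqref{wr} holds for all $\gamma$. By the Wronskian criterion the $f_\alpha$ are linearly dependent over $\C$, so $\phi\in\C(x)$.
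\end{proof}

\subsection*{Quadrics}

\begin{lemma}\label{exchange}
Let a ray be reflected in the confocal quadrics $Q_s$ and then $Q_t$, $s\ne t$, with tangent hyperplanes $\eta$ and $\xi'$. Then it can be reflected in $Q_t$ and then $Q_s$, with tangent hyperplanes $\xi$ and $\eta'$ defined over the same field, so that $\iota_{\xi'}\iota_\eta=\iota_{\eta'}\iota_\xi$. Also, reflection in $Q_s$ preserves the set of lines tangent to $Q_t$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the space of covectors vanishing on the incoming line. The tangent hyperplanes at its intersections with $Q_t$ are the $Q_t$-isotropic covectors that are $Q_t$-orthogonal to $\Lambda$. If $\zeta$ vanishes at the first vertex, then $Q_t(\eta,\zeta)=(s-t)q(\eta,\zeta)$. Hence
\begin{equation}\label{chasles}
\text{on such covectors, }\iota_\eta\text{ agrees with the $Q_t$-orthogonal reflection }R^t_\eta .
\end{equation}
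This proves the last assertion. It also shows that $\xi=R^t_\eta\xi'$ and $\eta'=R^s_\xi\eta$ are tangent hyperplanes of the required kind. In the Clifford algebra of $q$,
\[
\xi'\eta+\eta'\xi=\xi\eta+\eta\xi-2\,\frac{Q_t(\xi,\eta)-Q_s(\xi,\eta)}{s-t}=0,
\]
so the two products of reflections agree.
\end{proof}

We also need the billiard map of a single quadric $S=\{\langle x,x\rangle=0\}$. Let $S_{\rm null}$ be the set of points with null tangent hyperplane. For $x\notin S_{\rm null}$ with tangent hyperplane $\eta$, let $R_x$ be $-1$ on the span of $x$ and the vector $q\eta$, and $+1$ on its polar. Then $R_x$ preserves $S$ and agrees with $\iota_\eta$ modulo $x$. So the billiard map on chords is
\[
\beta(x_0,x_1)=(x_1,R_{x_1}x_0).
\]
It is a local isomorphism of $S\times S$ wherever $x_1\notin S_{\rm null}$. The swap $\tau(x_0,x_1)=(x_1,x_0)$ conjugates it to $\beta^{-1}$. It fixes the diagonal, where
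\begin{equation}\label{dbeta}
d\beta(v_0,v_1)=(v_1,2v_1-v_0).
\end{equation}
In particular $\beta$ has infinite order.

\subsection*{Reduced chains}

Among the chains obtained from a given one by the two moves, take a shortest. In each maximal string of confocal quadrics, use exchanges to bring equal quadrics together. We call the result \emph{reduced}. It splits into \emph{runs}. A run is either one vertex of transcendental type or a maximal string of vertices on one algebraic mirror. In a reduced chain consecutive vertices are distinct, and between two runs on the same quadric there is a mirror not confocal with it.

Let $F_{i,j}=Y_{x_i}\cdots Y_{x_j}$ and $F_{j+1,j}=E_{\ell_j}$.

\begin{proposition}\label{free}
In a reduced chain of curved mirrors, the following hold for all $i\le j$.
\begin{enumerate}
\item If $S_j$ is transcendental, then $x_j$ is not algebraic over $F_{i,j-1}$.
\item If $S_j$ is algebraic, consider the points of $\ell_{j-1}\cap S_j$, omitting $x_{j-1}$ if $i<j$ and $S_{j-1}=S_j$. Their Galois group over $F_{i,j-1}$ is the full symmetric group.
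\end{enumerate}
\end{proposition}

This is proved in Section~\ref{indep}.

\begin{proof}[Proof of Theorem~\ref{main}]
Both moves preserve $W$ and the product of the reflections. So it suffices to show that a nonempty reduced chain cannot have $E_{\ell_k}\subset E_{\ell_0}$. Suppose it does. Then $x_k=\ell_{k-1}\cap\ell_k$ is defined over $F_{1,k-1}$. By Proposition~\ref{free}, the last run lies on a quadric. Let $m$ be its length. Its first vertex has a conjugate over $F_{1,k-m}$, and the conjugate run ends with the same line. Thus $\beta^m$ and $\beta^m\tau$ send a generic chord to the same line. This forces $\beta^{2m}=1$, which is false.
\end{proof}

\section{Hypersurfaces in the space of lines}\label{geom}

A vertex ramifies only along special hypersurfaces of $\cL$, defined below. In this section we show that reflections lead away from such hypersurfaces.

\subsection*{Leaves}

For a transcendental mirror $S$, let $Z^r$ be the Zariski closure of its $r$-jets. A \emph{leaf} is a holomorphic germ satisfying all polynomial differential equations that $S$ satisfies. Every point of a dense Zariski-open subset of $Z^r$ is the $r$-jet of a leaf. This is Riquier's existence theorem, applied to a characteristic set of the prime differential ideal of $S$ \cite[Chapters VIII--IX]{Ri}. For an algebraic mirror, leaves are its smooth germs.

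A curved mirror that is not a quadric has the following property at its generic point.
\begin{equation}\label{flex}
\text{On each component of the asymptotic cone, the generic line has contact exactly $3$.}
\end{equation}
Indeed, if the cubic term of the graph vanishes on the whole asymptotic cone, then the mirror is a quadric by the Maschke--Pick--Berwald theorem \cite[Chapter II]{NS}, whose proof is a computation with jets. The cone is irreducible unless $d=3$. If $d=3$ and the cubic term vanishes on exactly one asymptotic field, then that field is real and its integral curves are lines, contrary to finite type. If a curved mirror is a quadric, then it has definite second fundamental form, again by finite type.

We fix a large $r$ and, for each mirror, a smooth dense Zariski-open set $Z$ of $r$-jets of leaves. On $Z$ we require a nondegenerate second fundamental form, a non-null tangent hyperplane, \eqref{flex} unless the mirror is a quadric, and nondegeneracy of $q$ on the space $x^\perp$ of covectors vanishing at $x$. A \emph{regular chain} is a complex chain with jets in these sets and with transversal reflections, in which consecutive vertices on one algebraic mirror are distinct. Regular chains with a given sequence of mirror types form a smooth variety. Each of their lines defines a submersion to $\cL$, as one sees by moving along leaves.

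\subsection*{Special hypersurfaces}

A tangent vector to $\cL$ at $\ell$ is a linear map $J$ from the $2$-plane $\hat\ell$ to $\C^{d+1}/\hat\ell$. The covectors of rank one are $y\otimes h:J\mapsto h(Jy)$, where $y\in\ell\subset h$. We call $(y,h)$ a \emph{flag}. A hypersurface in $\cL$ is \emph{special} if its conormals have rank one. Its flags then satisfy $h(dy)=0$, so they depend on at most $n$ parameters. Hence they depend on exactly $n$, and the hypersurface is locally a union of the $(n-1)$-dimensional \emph{pencils} $\{\ell:y\in\ell\subset h\}$. An irreducible algebraic special hypersurface is either the set $G_V$ of lines tangent to a hypersurface $V$, or the set of lines meeting a variety of codimension two \cite[Chapter 4, \S3]{GKZ}.

In the next four lemmas $S$ is a leaf and $\eta$ is its tangent hyperplane at $x$.

\begin{lemma}\label{berger}
Let $V$ be a germ with nondegenerate second fundamental form. Suppose that reflection in $S$ maps an open piece of $G_V$ to a special hypersurface. Then $V$ lies in an irreducible algebraic hypersurface of degree bounded in terms of $d$. If this hypersurface does not contain $S$, then $V$ and $S$ are confocal quadrics.
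\end{lemma}

\begin{proof}
Consider pairs $y\in V$, $x\in S$ with $x\in h=T_yV$. For fixed $x$, the covector $h$ runs through the section $\Sigma_x=V^*\cap x^\perp$ of the dual hypersurface. Its conormal is $y$ modulo $x$, which varies, so $\Sigma_x$ is not a hyperplane.

Normalize $q(\eta)=1$ and put $\nu=q\eta$, so that $\iota p=p-2\eta(p)\nu$. Reflection preserves the set of lines through $x$. The flag of the image therefore has the form $y'=\iota y+\rho x$, $h'=\iota h$. Using $dh(y)=0$, the equation $dh'(y')=0$ becomes
\[
2\,d\eta\bigl(\eta(y)\,qh-h(\nu)\,y\bigr)=\rho\,h(dx).
\]
Let $\mathsf A$ be the inverse of the second fundamental form of $S$, viewed as a quadratic form on $x^\perp$ with kernel $\eta$. We obtain, for some function $\mu$,
\[
h(\nu)\,y\equiv\eta(y)\,(q-\mu\mathsf A)h\pmod x .
\]
Thus $(q-\mu\mathsf A)h$ is conormal to $\Sigma_x$. So $q(h)=\mu\mathsf A(h)$, and differentiating along $\Sigma_x$ gives $\mathsf A(h)\,d\mu=0$. As $q$ is irreducible on $x^\perp$ and not proportional to $\mathsf A$, the function $\mu$ is constant on $\Sigma_x$. Hence $\Sigma_x$ is a piece of the quadric $q=\mu\mathsf A$.

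For some $D=D(d)$ we have $\binom{D+n+1}{n+1}>\binom{2D+n}n$. So a nonzero polynomial of degree $D$ vanishes on $V^*$ to order greater than $2D$ at a given generic $h$. It vanishes on every conic in $V^*$ through $h$, hence on the infinitely many $\Sigma_x$ through $h$, hence on $V^*$. This proves the first assertion.

Now let $V$ denote the algebraic hypersurface and assume $S\not\subset V$. Take a Whitney stratification of $V^*$. A hyperplane that is not transversal to it lies in the dual variety of a stratum. These dual varieties, other than $V$, cannot contain the nondegenerate germ $S$. So for generic $x\in S$ the section $V^*\cap x^\perp$ is transversal. By Thom's isotopy lemma and Bertini's theorem it is reduced and irreducible. Therefore $V^*$ is a quadric $Q$, and on $x^\perp$ we have $Q-tq\in\C\mathsf A$ for some $t=t(x)$. Thus $(Q-tq)\eta\in\C x$ and $(Q-tq)(\eta)=0$. Differentiating gives $dt=0$, so $S$ is confocal with $V$.
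\end{proof}

A \emph{glancing family} is a connected $(2n-2)$-dimensional manifold $B$ of pairs $(x,\ell)$, with $\ell$ tangent to $S$ at $x$, that is immersed in $\cL$ and submerses to $S$. We shrink $B$ so that either all its lines are asymptotic or none is.

An algebraic hypersurface $\fd\not\supset G_S$ meets each $\PP(T_xS)$ in a nonempty hypersurface. This uses $d\ge3$. Hence $\fd$ contains a non-asymptotic glancing family, or an asymptotic one with contact $3$, or else $S$ is a quadric.

\begin{lemma}\label{unique}
Let a special hypersurface contain a glancing family $B$. At a generic point of $B$, each of its branches other than $G_S$ equals one smooth germ $G_B$ that depends only on $B$. The flags of $G_B$ differ from $(x,\eta)$ in both entries, and its pencils are transversal to $G_S$. If $B$ is asymptotic, there is no such branch.
\end{lemma}

\begin{proof}
The conormal space of $B$ is a plane containing $x\otimes\eta$. Let $y\otimes h$ lie in it. If $y=x$, then $h$ annihilates $dx(TB)=T_xS$, so $h=\eta$. If $h=\eta$ and $y\ne x$, then $d\eta$ vanishes on $\ell$, contrary to nondegeneracy. So any other element of rank one has $y\neq x$ and $h\ne\eta$, and is then unique up to scale.

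If $B$ is asymptotic, write $S=\{f=0\}$ and $\ell=\{x+se\}$, and regard $J$ as a function of $s$. Differentiating $f(x)=f'(x)e=0$ shows that the conormal plane is spanned by $f'J(0)$ and $f'J'(0)+f''(e,J(0))$. By nondegeneracy, only multiples of the first have rank one.

At a generic point of $B$, the limiting conormals of a branch are conormal to $B$ (Whitney's condition (a)). They have rank one, and the branch contains the pencils of the limiting flags. If these flags are $(x,\eta)$, the branch is $G_S$. Otherwise $x\otimes\eta$ does not vanish on the pencils. Curves in them through the points of $B$ then sweep out a smooth hypersurface transversal to $G_S$, and this is the branch.
\end{proof}

Let $\pi(x,\ell)=\ell$ for $x\in S\cap\ell$. Near a non-asymptotic tangent line, $\pi$ is a double cover branched over $G_S$. Let $\tau$ be its deck involution, let $\iota$ be the reflection, and put $\beta=\tau\iota$. Both involutions fix the hypersurface $\pi^{-1}G_S$ pointwise, so $d\beta$ is unipotent there. The line after $m$ reflections is given by $\pi\beta^m$.

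\begin{lemma}\label{fold}
Let $\fd\not\supset G_S$ be an analytic hypersurface containing a non-asymptotic glancing family $B$. Suppose that $\pi\beta^m\pi^{-1}\fd$ is special for some $m\ge1$. Then near a generic point of $B$, the hypersurface $\fd$ is special and is preserved by reflection in $S$.
\end{lemma}

\begin{proof}
Put $\Theta=\pi^{-1}\fd$. The germ $\pi^{-1}G_B$ is smooth by transversality, so Lemma~\ref{unique} gives $\beta^m\Theta=\pi^{-1}G_B$. Applying $\tau$ gives $\beta^{-m}\Theta=\pi^{-1}G_B$. Thus $\beta^{2m}$ preserves the ideal of $\Theta$. Since $\beta$ acts unipotently on jets of every order, $\beta$ itself preserves this ideal. Hence $\iota\Theta=\Theta$ and $\fd=G_B$.
\end{proof}

\begin{lemma}\label{cusp}
Let an analytic hypersurface $\fd$, possibly $G_S$, contain a glancing family $B$ with contact $3$. For every $m\ge1$, some regular run of $m$ reflections in $S$ maps an open piece of $\fd$ to a hypersurface that is not special.
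\end{lemma}

\begin{proof}
Each line near $B$ has three intersection points with $S$. Allowing all choices at all steps gives a finite flat correspondence on $\cL$, which maps $\fd$ onto a hypersurface containing $B$. By Lemma~\ref{unique}, at a generic point of $B$ the only special branch of this image is $G_S$. So it suffices to find a regular run near such a point, starting in $\fd$, whose last line is not tangent to $S$.

Take a sequence in $\fd\setminus B$ tending to that point. Rescale the three intersection parameters to diameter one and pass to a limit triple. Put a simple point of this triple at the origin. Then $f(x+se)=\alpha_1s+\alpha_2s^2+\cdots$ rescales to a multiple of $s(s^2-\sigma s+p)$ with $p\ne0$. Reflection changes the sign of $\alpha_1$ and changes $\alpha_2$ by $O(\alpha_1)$. In the limit it therefore replaces $p$ by $-p$. The new triple has distinct points unless $\sigma^2=-4p$, in which case we call the chosen point bad.

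If the triple has a double point, then $\sigma^2=4p$ and its simple point is not bad. If it has distinct points $v_i$, normalized by $\sum v_i=0$, then $v_i$ is bad exactly when $21v_i^2=2\sum v_l^2$. Two bad points would be opposite and the third would be zero, which contradicts this equation. So at every step we can choose a point that is neither bad nor the previous vertex.
\end{proof}

Quadrics need a separate argument.

\begin{lemma}\label{quadric}
Let $S$ be a curved quadric, and let $\fd$ be an irreducible algebraic hypersurface that contains no non-asymptotic glancing family. Assume that $\fd$ is not special, or that $\fd=G_V$ for a curved $V$ not confocal with $S$. Then the conclusion of Lemma~\ref{cusp} holds.
\end{lemma}

\begin{proof}
Let $\Theta\subset S\times S$ be an irreducible hypersurface of chords lying over $\fd$. Both endpoints dominate $S$, since otherwise the lines of $\fd$ would meet a fixed variety of codimension two. So $\beta^{\pm1}$ are regular reflections at its generic point. The same holds for its iterates, as long as they lie over non-special hypersurfaces. The iterates of $\tau\Theta$ are the backward iterates of $\Theta$, up to $\tau$. If the lemma fails, we therefore reach a special hypersurface in both directions. This gives $\Theta'$ and $\Theta''=\beta^r\Theta'$, with $r\ge2$, both lying over special hypersurfaces. Those strictly between them lie over non-special hypersurfaces or over $G_V$. None contains a non-asymptotic glancing family, because $\beta$ and $\tau$ fix such families.

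\emph{Step 1. Each of $\Theta',\Theta''$ has one of three forms, for a hypersurface $N\subset S$.}
\begin{itemize}
\item[(a)] $\{x_0\in N\}$ for $\Theta'$, or $\{x_1\in N\}$ for $\Theta''$.
\item[(b)] $d=3$, and the ruling of one family through $x_0$ meets the ruling of the other family through $x_1$ in a point of $N$.
\item[(c)] $\{\langle x_0,x_1\rangle=2u(x_0)u(x_1)\}$, with $u$ linear and $N=S\cap\{u=0\}$. These are the chords tangent to the quadric $U=\{\langle y,y\rangle=u(y)^2\}$.
\end{itemize}
If the lines meet a variety of codimension two, that variety lies in $S$. Otherwise the tangents to $S$ from its points would give a non-asymptotic glancing family. This is case (a).

Suppose instead that the lines are tangent to a hypersurface $U\ne S$. For generic $y\in U$ put $h=T_yU$ and $\Sigma_y=\{x\in S\cap h:\langle x,y\rangle=0\}$. This is a quadric of rank $n$, or of rank $n-1$ if $h$ is tangent to $S$. If the rank is one, then $d=3$ and the lines lie in a curve of tangent planes of $S$, which is case (b).

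Let the rank be at least two. The pairs $(y,x)$ with $x\in\Sigma_y$ depend on $2n-2$ parameters. No component of this set dominates $S$, since $xy$ is a non-asymptotic tangent line. So for fixed $x$, the point $y$ fills a component of $U\cap T_xS$. All tangent spaces of this component contain $x$, so it is a cone with vertex $x$. Hence $U$ contains the cone over $\Sigma_y$ with vertex $y$. A generic section of $U$ by a $3$-plane is then doubly ruled, so $U$ is a quadric. All its lines touch $S$, so $U\cap S$ is a double divisor, necessarily a double hyperplane section. This is case (c). The hypersurface in (c) is irreducible, as its generic fibre is an irreducible hyperplane section of $S$; for $d=3$ this uses that $U$ is smooth.

Write $N',N''$ for the two hypersurfaces $N$.

\emph{Step 2. Both $N'$ and $N''$ lie in $S_{\rm null}$.} Otherwise take a generic point $x\notin S_{\rm null}$ of one of their components, and a line $R\subset S$ through $x$ contained in neither. Near $(x,x)$, each of $\Theta',\Theta''$ meets $R\times R$ in one or both of the curves $x_0=x$ and $x_1=x$. The map $\beta$ is regular there and preserves $R\times R$. But by \eqref{dbeta}, for $r\ge2$ the map $\beta^r$ sends neither of these curves to either of them.

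\emph{Step 3. Some cases are excluded by the neighbour of $\Theta'$ or $\Theta''$ lying between them.} In case (b) the chord lies in a null plane that contains a ruling through each endpoint. The reflected plane is null and contains a ruling, so it is tangent to $S$ at a point of $S_{\rm null}$. The neighbour is then also of type (b), which is impossible. If $S$ is a round sphere, then (a) and (c) are level sets of the squared angular momentum about its centre. They are invariant, and are excluded as well.

Now use the real normal forms of $S$: a diagonal form, or $x_d=\sum b_ix_i^2$. They show that $S_{\rm null}$ contains a hyperplane section only if $S$ is a quadric of revolution, and that the pole of the section is then a focus $F$ on the axis. The focus may be imaginary or at infinity. Let $\Phi_F$ be the special hypersurface whose flags have null hyperplanes through $F$. The product of the two foci belongs to the confocal pencil. So by \eqref{chasles}, reflection maps $\Phi_F$ to the corresponding hypersurface of a focus, and $\Phi_F$ is excluded too. This disposes of (c) with $U$ singular. It also disposes of (a) with $N$ at infinity, which happens only for a paraboloid of revolution.

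\emph{Step 4. The remaining cases.} Take a coordinate $2$-plane that cuts $S$ in a conic $\Gamma$ other than a circle. Then $\beta$ preserves $\Gamma\times\Gamma$. Let $\mathcal E\subset\Gamma\times\Gamma$ be the curve of chords tangent to a generic confocal conic. As in Poncelet's theorem, the smooth part of $\mathcal E$ is an elliptic curve or $\C^*$, on which $\beta$ extends to a translation of infinite order. So we can choose a real function $\hgt$ on it with
\[
\hgt\circ\beta=\hgt+1,\qquad \hgt\circ\tau=-\hgt .
\]
The fixed points of $\tau$ are the $(x,x)$ with $x\in S_{\rm null}$. The other points with $x_0\in S_{\rm null}$ have height $1$, and the other points with $x_1\in S_{\rm null}$ have height $-1$.

Let $A'$ and $A''$ be the sets of heights of the points of $\Theta'\cap\mathcal E$ and $\Theta''\cap\mathcal E$ off the diagonal. They are finite. In case (a), $A'=\{1\}$ or $A''=\{-1\}$ respectively. In case (c) the set is symmetric about $0$. It is nonempty because $U$ cuts the plane in a smooth conic not confocal with $\Gamma$; otherwise the confocal pencil would contain a form of rank one and $\Gamma$ would be a circle. In all cases $\max A'\ge-\min A'$ and $-\min A''\ge\max A''$.

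The forward orbit of a highest point of $\Theta'$ has no reflection in $S_{\rm null}$, so $\beta^r$ is regular there as a map of $S\times S$. Hence $\max A''\ge\max A'+r$. In the same way $\min A'\le\min A''-r$. The four inequalities give $\max A'\ge\max A'+2r$, a contradiction.
\end{proof}

Call a constructible subset of $\cL$ \emph{large} if it contains a dense subset of an irreducible hypersurface that is not special.

\begin{proposition}\label{large}
Let $S$ be a curved mirror and $m\ge1$, with $m=1$ if $S$ is transcendental. For a constructible set $A\subset\cL$, let $A'$ be the set of last lines of regular runs of $m$ reflections of type $S$ that start in $A$.
\begin{enumerate}
\item If $A$ is large, so is $A'$.
\item Let $A$ be dense in $G_V$, with $V$ curved and algebraic. Then $A'$ is large, unless $S$ and $V$ are confocal quadrics, possibly equal. If they are distinct confocal quadrics, then $A'$ is dense in $G_V$.
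\end{enumerate}
\end{proposition}

\begin{proof}
The set $A'$ is constructible, so it is large once it contains a piece of a non-special analytic hypersurface. If $S=V$ is not a quadric, use Lemma~\ref{cusp}. Otherwise take a generic leaf of $S$ and use the three alternatives stated before Lemma~\ref{unique}. The first is covered by Lemmas~\ref{fold} and \ref{berger}, the second by Lemma~\ref{cusp}, and the third by Lemma~\ref{quadric}. The last assertion follows from Lemma~\ref{exchange}.
\end{proof}

\section{Independence of the vertices}\label{indep}

In this section we prove Proposition~\ref{free}. We first need two lemmas about a transcendental mirror $U$. Let $\cG_U$ be the irreducible variety of pairs consisting of a jet in $Z$ and a line tangent to it. It dominates $\cL$. Otherwise the tangent lines of all leaves would lie in one algebraic hypersurface, whose conormals would confine the leaves to an algebraic hypersurface of $\PP^d$.

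\begin{lemma}\label{ramify}
Let $F$ be a differential field containing rays $\ell$ and $\ell'$. Let $z$ be a vertex of transcendental type $U$ on $\ell$, with $Y_z$ and $F$ linearly disjoint over $E_\ell$. Let $z'$ be a vertex on $\ell'$ that is algebraic over $FY_z$ but not over $F$. Then at each generic point of $\cG_U\times_\cL\operatorname{Spec}F$, the covector $z\otimes T_zU$ also has rank one in the coordinates of $\ell'$.
\end{lemma}

\begin{proof}
The line $\ell$ meets the Taylor series of the mirror at $z$ where $s(w+\alpha_2s+\cdots)=0$. Here $w\in K_z[b]$ has degree one. Let $O$ be the completion of $K_z[b]_{(w)}$. It contains $E_\ell$ because $\cG_U$ dominates $\cL$, and $\alpha_2$ is a unit in it. The second root $s\in wO$ gives a second vertex $\tau z\ne z$ on $\ell$, and thus an involution $\tau$ of $O$. This involution commutes with the derivations, fixes $E_\ell$ and the residue field, and satisfies $\tau w=-w+O(w^2)$.

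Extend scalars from $E_\ell$ to $F$, and complete at the given generic point, to get a ring $O_F$. By Lemma~\ref{fields} and flatness, $F$, $Y_z$ and $\tau Y_z$ are linearly disjoint over $E_\ell$ in its fraction field. Hence the elements of $FY_z$ fixed by $\tau$ lie in $F$.

The fixed ring $O'\subset O_F$ is a complete discrete valuation ring with uniformizer $H=w\,\tau w$. Implicit differentiation shows that the derivations map $O_F$ into $w^{-1}O_F$, and that $w\,dw$ is a unit times $z\otimes T_zU$ modulo $w$. Therefore the derivations preserve $O'$, and $dH$ reduces to a nonzero multiple of $z\otimes T_zU$.

Let $t'$ be a conjugate over $FY_z$ of the first coordinate of $z'$. It is a Puiseux series in $H$ over an unramified extension $O''$ of $O'$. By \eqref{burgers} it satisfies $(\partial_{b'_l}-t'\partial_{a'_l})t'=0$. We may assume that $t'$ has no pole, by passing to $1/t'$ and exchanging $a'$ and $b'$. Suppose that
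\[
t'=t_0+\gamma H^\alpha+\cdots,\qquad t_0\in O'',\quad\gamma\text{ a unit},
\]
where $\alpha$ is the least non-integer exponent. The terms of order $\alpha-1$ in the equation give $(\partial_{b'_l}-t_0\partial_{a'_l})H\equiv0$ for all $l$. So $dH$ annihilates the directions of the lines through one point of $\ell'$, and has rank one.

If the conclusion fails, all conjugates $t'$ are therefore unramified over $O'$. The coefficients of their minimal polynomial are then fixed by $\tau$, and so lie in $F$. This contradicts the hypothesis on $z'$.
\end{proof}

\begin{lemma}\label{bitangent}
Let $U$ be a transcendental curved mirror and $S$ any curved mirror. There are leaves of these types, again written $U$ and $S$, with jets in the chosen open sets, such that $G_U\neq G_S$ and $G_U$ contains a non-asymptotic glancing family of $S$.
\end{lemma}

\begin{proof}
Let $S$ be algebraic, and take a generic leaf $U$. Then $G_S$ contains a glancing family $B$ of $U$. By Lemma~\ref{unique}, applied to $U$, this family is non-asymptotic and the pencils of $G_S$ are transversal to $G_U$. So the flags along $B$ fill an open set of flags of $S$, and $B$ is also a glancing family of $S$. It is non-asymptotic for $S$, again by Lemma~\ref{unique}.

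Let $S$ be transcendental. We claim that a generic line carries at least two flags of type $S$. This is clear if the flags depend on more than $n+1$ parameters. Otherwise the leaves are locally the level sets of a function. By \eqref{flex}, this function has two critical points on a generic line near an asymptotic line, which proves the claim.

So we can choose leaves $U$ and $S$ that touch a generic line non-asymptotically, with different flags. Then $B=G_U\cap G_S$ is smooth of dimension $2n-2$. If the points of contact agreed along $B$, its lines would be tangent to the transversal intersection $U\cap S$, and would depend on at most $2n-3$ parameters. If the tangent hyperplanes agreed along $B$, its lines would depend on $n-1$ parameters. So generically both entries of the flags differ. The pencils of $G_S$ are then transversal to $G_U$, and $B$ submerses to $S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{free}]
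We use induction on $j-i$, for the chain and its reverse together. The case $i=j$ is Lemma~\ref{fields}. Let $i<j$ and put $F=F_{i+1,j-1}$, $U=S_i$ and $V=S_j$. By induction and Lemma~\ref{fields}(iii), the variety $X$ of regular chains with mirrors $S_{i+1},\dots,S_{j-1}$ is irreducible. The field $F$ is the union of its function fields as the jet order $r$ grows.

\emph{Case 1: $V$ is algebraic.} If $j=i+1$ and $U=V$, use Lemma~\ref{fields}(ii). Otherwise let $M$ be the splitting field over $F$ of the points in (ii). By induction its group is symmetric. Suppose that the group becomes smaller over $FY_{x_i}$.

Then $U$ is algebraic, since otherwise $FY_{x_i}/F$ is regular. By induction the conjugates of $x_i$ over $F$ also have a full symmetric group, so $F(x_i)/F$ has no intermediate fields. Hence $x_i$ is defined over $M$ but not over $F$. The extension $M/F$ has only one quadratic subfield. So, if $\Delta_U$ and $\Delta_V$ denote the discriminants of the intersections with a line,
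\begin{equation}\label{square}
\Delta_U(\ell_i)\,\Delta_V(\ell_{j-1})\text{ is a square in }F .
\end{equation}
Omitting a root defined over $F$ changes a discriminant only by a square.

The discriminant $\Delta_V$ vanishes simply on $G_V$. The zero set of $\Delta_U$ is a union of special hypersurfaces. Start from the generic points of $G_V$ and apply Proposition~\ref{large} to the runs between $\ell_{j-1}$ and $\ell_i$, in reverse order. Since the chain is reduced, there are two possibilities. Either the final set is large, or all intermediate mirrors are quadrics confocal with $V$ and different from it, the final set is dense in $G_V$, and $U\ne V$. Note that if $V$ is a quadric, then $S_{j-1}\ne V$, because $M\ne F$.

In both cases some chain in $X$ has $\Delta_U(\ell_i)\neq0$, while $\ell_{j-1}$ is a simple zero of $\Delta_V$. As $X$ is smooth and irreducible and $X\to\cL$ is a submersion, this contradicts \eqref{square}.

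\emph{Case 2: $V$ is transcendental.} Suppose that $x_j$ is algebraic over $FY_{x_i}$. It is not algebraic over $F$, so $U$ is transcendental. By Lemma~\ref{fields}(iii), $x_i$ is algebraic over $FY_{x_j}$. Also $j>i+1$, since otherwise $x_j$ would have transcendence degree $n+1$ over $K_{x_i}$ by Lemma~\ref{fields}(i), while $Y_{x_i}$ has transcendence degree $n$.

Let $x_{i+1},\dots,x_{i+m}$ be the run following $x_i$, of type $S$, and let $\mathcal R$ be the irreducible variety of such regular runs. By induction, $F_{i+1,i+m}$ and $N=F_{i+m+1,j}$ are linearly disjoint over $E_{\ell_{i+m}}$. Let $\mathcal X$ be any component of the variety $\mathcal R\times_\cL\mathcal R$ of pairs of runs with the same last line. Glue two copies of $F_{i,j}$ over $N$, using a minimal prime of the tensor product that lies over the generic point of $\mathcal X$. Mark the second copy by primes, and put $\tilde F=FF'$.

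The field $\tilde F$ is generated by $F$ and the second run, and that run is algebraically independent of $F_{i,j}$ over $E_{\ell_{i+m}}$. So $Y_{x_i}$ is linearly disjoint from $\tilde F$ over $E_{\ell_i}$. By symmetry $x_i'$ is not algebraic over $\tilde F$. On the other hand $x_i'$ is algebraic over $F'Y_{x_j}$, hence over $\tilde FY_{x_i}$.

Lemma~\ref{ramify} now applies. It says that the conormal of $G_U$, transported along one run and back along the other, has rank one at the generic points of $\cG_U\times_\cL\mathcal X$ lying over the generic line. Every component of this variety has such a generic point, since $\mathcal X\to\cL$ is a submersion. The condition is closed, so it holds for all leaves and all pairs of regular runs.

Take the leaves of Lemma~\ref{bitangent}. A glancing run of $2m$ reflections in $S$ is such a pair, so $\pi\beta^{2m}\pi^{-1}G_U$ is special. By Lemmas~\ref{fold} and \ref{berger}, the leaf $U$ is algebraic of bounded degree. But the monomials up to that degree are linearly independent on the transcendental mirror, so one of their Wronskians is nonzero. We could have chosen $r$ and $Z$ so that this Wronskian has no zeros on $Z$. This contradiction completes the proof.
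\end{proof}

\section{Relation to periodic billiards}\label{billiards}

A smooth function vanishes to infinite order at almost every point of its zero set. So at almost every point of a hypersurface, the second fundamental form has formally constant rank. If it is degenerate there, its kernel integrates to a linear subspace of the formal hypersurface, by the usual Codazzi argument. Thus almost every point of finite type is curved.

Suppose now that periodic trajectories with reflections have positive measure. Then for some chain, $W$ is the identity on a set of positive measure. The maps $\ell_0\mapsto x_j$ are submersions. At almost every point of this set, therefore, all mirrors are curved and $W$ is the identity to infinite order, so Theorem~\ref{main} applies.

\begin{proof}[Proof of Theorem~\ref{sphere}]
(i) Every trajectory has reflections, since $\Omega$ contains no great circle. So we obtain a nonempty billiard trajectory whose chain reduces to the empty chain.

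Suppose first that none of its mirrors is a quadric. The first move is then a cancellation, so $x_{j+1}=\pm x_j$ for some $j$, and the mirrors agree to infinite order up to this sign. The trajectory leaves $x_j$ with a velocity $e$ pointing into $\Omega$. It arrives at $\pm x_j$ with velocity $\pm e$, which must point out of $\Omega$. Hence the sign is minus and (A) holds.

Suppose next that some mirror is a quadric $\{Q=0\}$. It has signature $(1,d)$, as it is curved. Orient the lines by bivectors $\omega_j=\iota_j\omega_{j-1}$. To a vertex $x$ on this quadric with incoming bivector $x\wedge e$, attach the number $c=Q(x,e)$. For the original trajectory, the sign of $c$ records the side on which $\Omega$ lies.

An exchange preserves $c$. Indeed, by \eqref{chasles} the maps $\iota_\eta$ and $R^t_\eta$ agree on the annihilator of the line, and both have determinant $-1$. So they act in the same way on its bivector. The second map preserves the quadric $Q_t$ and carries one position of the vertex to the other. Two vertices that cancel have opposite values of $c$. This gives (Q).

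(ii) Each of (A) and (Q) produces a boundary point at which $\Omega$ is not convex. This settles the convex case.

Let $\partial\Omega$ be real-analytic. If (A) holds, then $\partial\Omega$ has components $\Gamma$ and $-\Gamma$, and $\Omega$ and $-\Omega$ lie on opposite sides of $\Gamma$. If $\Gamma\ne-\Gamma$, then both $\Omega$ and $-\Omega$, being connected, lie on the side of $\Gamma$ that contains $-\Gamma$. So $\Gamma=-\Gamma$, and its sides are exchanged. If (Q) holds, then both ovals of the quadric are boundary components. But then $\Omega$ lies between them, where $Q$ has a constant sign, so (Q) is impossible.

The asymptotics \eqref{weyl} and \eqref{dtn} now follow from \cite{Iv,HI}. Finally, a boundary of positive curvature has finite type. So does a compact analytic hypersurface in an open hemisphere, since it contains no great circle.
\end{proof}

\begin{remark}\label{euclid}
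Consider a physical trajectory $\gamma(T)$ in $\R^d$ with initial unit velocity $e$. After $k\ge1$ reflections, $\gamma(T)=\iota_k\cdots\iota_1(\gamma(0)+Te)$. If the product of the reflections were the identity, then $|\gamma(T)-\gamma(0)|=T$ and $\gamma$ would be straight. So if the mirrors are curved, $W$ never agrees with an isometry to infinite order. By the argument at the start of this section, for mirrors of finite type the rays that are returned to their own line form a null set. This proves the assertions of Remark~\ref{rem}(iii).
\end{remark}

\end{document}
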